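\documentclass[11pt,oneside]{amsart}

\title{Infinite time universal equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ET}{E_{\infty T}}
\newcommand{\Tur}{\mathord{\equiv_T}}
\newcommand{\res}{{\restriction}}

\begin{document}
\begin{abstract}
  We construct a countable Borel equivalence relation which is
  universal for infinite time computable reductions, but to which even
  the universal treeable relation has no countable-to-one Borel
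  homomorphism.  In particular, a measure universal relation need not
  be universal, and the same holds within the treeable relations.  The
  proof rests on a method of reconstructing a point of the torus from
  unreliable information about its orbit.  The same method shows that
  the universal treeable relation is not Borel reducible to Turing
  equivalence, which strengthens a recent theorem of Steifer.  Lastly,
  we show that universality and treeable universality are
  $\mathbf\Sigma^1_2$-complete properties.
\end{abstract}
\maketitle

\section{Introduction}

The theory of countable Borel equivalence relations is organized
around three benchmarks.  Recall that a \emph{reduction} from $E$ to
$F$ is a function $f$ satisfying
\[x\mathrel{E}y\iff f(x)\mathrel{F}f(y),
\]
and that $E\leq_BF$ means that there is a Borel reduction.  The least
nonsmooth relation is eventual equality $E_0$.  The greatest is the
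orbit relation $E_\infty$ of the shift action of the free group $F_2$
on $2^{F_2}$, and the countable relations bireducible with it are
called \emph{universal} (see \cite{djk}).  Between these lies the
restriction $\ET$ of $E_\infty$ to the points with trivial stabilizer.
It is the greatest of the \emph{treeable} relations, those whose
classes are the components of an acyclic Borel graph
\cite[Theorem~3.17]{jkl}.

Coskey and Hamkins \cite{ch} proposed to compare equivalence relations
using reductions computed by an infinite time Turing machine with a
real parameter.  The resulting order is written $\leq_c$.  They
pointed out that the usual proofs of non-reducibility exclude all
measurable reductions, and they asked whether $\leq_c$ and $\leq_B$
differ on Borel relations.  Taken literally, this can be answered by
an earlier construction of Adams and Kechris \cite{ak}, who assembled
two relations from a continuum of incomparable pieces so that a
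reduction amounts to a uniformization of a given Borel set.  But both
of those relations are made for the purpose, and one would like to
know whether the two theories can disagree about which relations lie
above a benchmark.  For $E_0$ they cannot: if $F$ is Borel and
$E_0\leq_cF$, then $F$ is not smooth, and so $E_0\leq_BF$ by
\cite{hkl}.  For $E_\infty$, a related question was raised by Marks,
Slaman and Steel \cite{mss} (see also \cite{marks}).  They asked
whether a countable Borel equivalence relation must be universal if it
is \emph{measure universal}, that is, if every other such relation,
equipped with any Borel probability measure, Borel reduces to it off a
null set.

In this article we show that the theories disagree at both $\ET$ and
$E_\infty$.  Our main result, Theorem~\ref{thm_main}, gives a
countable Borel equivalence relation $E^*$ such that
$E_\infty\leq_cE^*$, although there is not even a countable-to-one
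Borel homomorphism from $\ET$ to $E^*$.  A restriction of $E^*$ is
universal treeable for infinite time reductions but not for Borel
ones.  Moreover, the relations which are universal for infinite time
reductions contain, under $\leq_B$, a copy of the Borel sets ordered
by inclusion.  The method also has consequences which do not mention
infinite time machines.  We show that $\ET$ is not Borel reducible to
Turing equivalence $\Tur$, and that the properties of being universal
and of being universal treeable are $\mathbf\Sigma^1_2$-complete.

The closest earlier work is that of Steifer \cite{steifer}, who
recently proved that $\Tur$ is not universal, by showing that the
range of a countable-to-one Borel Turing invariant function meets
every cone.  We borrow the central devices of his proof: tagging the
outputs to make the function injective, guessing programs from a
finite table, and correcting the resulting errors by a recursive vote.
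We apply them to a treeable relation on the torus, where the vote
reconstructs the input point itself.  The rigidity of the action of
$\SL_2(\ZZ)$ on the torus has been used in a different way in the
study of treeable relations by Hjorth \cite{hjorth} and Conley-Miller
\cite{cm}.  The idea of obstructing Borel reductions by a failure of
uniformization comes from \cite{ak}.

This paper is organized as follows.  In the second section we prove
the reconstruction result.  In the third, we introduce our treeable
relation and study its homomorphisms into the Turing degrees and the
infinite time degrees.  In the fourth we construct $E^*$ and prove the
main theorem.  In the last section we compute the complexity of
universality, and we collect the relations discussed in
Figure~\ref{fig_summary}.

\section{Reconstructing points of the torus}

Let $\TT=\RR^2/\ZZ^2$, with Haar probability measure $\mu$ and the
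metric $d$ induced by the Euclidean norm.  For the purposes of
computability, a point of $\TT$ is identified with the binary
expansions of its representative in $[0,1)^2$.  Thus $x\leq_Ty$ if and
only if $y$ computes a sequence of rational points $x_n$ with
$d(x_n,x)\leq2^{-n}$.  The group $\SL_2(\ZZ)$ acts on $\TT$,
preserving both $\mu$ and Turing degrees.

\begin{lem}
  \label{lem_group}
  There is a free subgroup $G$ of $\SL_2(\ZZ)$ with basis
  $a_1,\ldots,a_{128},b,c_0,c_1,\ldots$ such that the set
  $S=\{a_i^{\pm1}:1\leq i\leq128\}$ has the following property.  For
  each nonzero $v\in\RR^2$, we have $|sv|\geq2|v|$ for all $s\in S$
  with at most one exception.
\end{lem}

\begin{proof}
  Let $h=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$
  and $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$,
  and put $h_i=u^ihu^{-i}$ for $1\leq i\leq130$.  The eigenlines of
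  $h_i$ are spanned by the vectors $(i+\frac{1\pm\sqrt5}2,1)$, so
  these $260$ lines are distinct.  Choose pairwise disjoint open
  neighborhoods of them in the projective line.  If $N$ is large
  enough, then whenever a line lies outside the neighborhood of the
  contracting line of $h_i^{\pm N}$, that matrix at least doubles
  lengths along it and carries it into the neighborhood of the
  expanding line.  Hence each nonzero vector is at least doubled by
  all but at most one of the $h_i^{\pm N}$, and by the ping-pong lemma
  the $h_i^N$ freely generate a free group.  Let $a_i=h_i^N$ for
  $i\leq128$, and let $b,c_0,c_1,\ldots$ be a basis for a subgroup of
  $\langle h_{129}^N,h_{130}^N\rangle$ of infinite rank.
\end{proof}

We fix $G$ and $S$ for the rest of the paper; note that $|S|=256$.
The doubling property will be used twice.  The first use is an
expansion estimate of the kind familiar from Gabber-Galil \cite{gg}.
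For $B\subset\TT$, let
\[B^+=\{x\in\TT: sx\in B\text{ for more than $64$ elements $s\in S$}\}.
\]

\begin{lem}
  \label{lem_expand}
  The group generated by $S$ acts ergodically on $\TT$.  Moreover, if
  $B$ is measurable and $\mu(B)\leq1/64$, then $\mu(B^+)\leq\mu(B)/2$.
\end{lem}

\begin{proof}
  Consider the self-adjoint operator $Mf=\frac1{256}\sum_{s\in
    S}f\circ s$ on $L^2(\TT)$.  The characters of $\TT$ are the
  functions $\chi_v(x)=\exp(2\pi i\det(v,x))$ for $v\in\ZZ^2$, and
  $\chi_v\circ s=\chi_{s^{-1}v}$.  So if $f=\sum_{v\neq0}\hat
  f(v)\chi_v$ has mean zero, then
  \[256\,|\langle Mf,f\rangle|\leq
  \sum_{v\neq0}\sum_{s\in S}|\hat f(v)|\,|\hat f(sv)|.
  \]
  Call the pair $(v,s)$ exceptional if $|sv|<2|v|$.  The involution
  $(v,s)\mapsto(sv,s^{-1})$ preserves the summand and sends each
  nonexceptional pair to an exceptional one.  Hence the sum is at most
  twice the sum over the exceptional pairs.  Each $v$ is the first
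  coordinate of at most one exceptional pair, so by the Cauchy-Schwarz
  inequality the latter sum is at most $\|f\|\cdot16\|f\|$.  It
  follows that $M$ has norm at most $1/8$ on the functions of mean
  zero, and in particular the action is ergodic.

  Now, if $\mu(B)\leq1/64$, then
  $\|M1_B\|^2\leq\mu(B)^2+\mu(B)/64\leq\mu(B)/32$.  Since $M1_B>1/4$
  on $B^+$, we obtain $\mu(B^+)\leq16\|M1_B\|^2\leq\mu(B)/2$.
\end{proof}

The second use is to show that a point is determined by rough
information about its orbit, even when much of that information is
wrong or missing.  Fix a rational $\rho>0$ such that $4\rho\|s\|<1$
for all $s\in S$.

\begin{defn}
  A \emph{reading} is a partial function $p$ from $S^{<\omega}$ to the
  rational points of $\TT$.  For $s\in S$, let $p_s$ be the reading
  $p_s(w)=p(s^\frown w)$.
  \begin{itemize}
  \item A point $x$ \emph{fits $p$ to depth $0$} if $p(\emptyset)$ is
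    defined and $d(x,p(\emptyset))<\rho$.
  \item A point $x$ \emph{fits $p$ to depth $n+1$} if it fits $p$ to
    depth $0$, and $sx$ fits $p_s$ to depth $n$ for at least $192$
    elements $s\in S$.
  \end{itemize}
\end{defn}

\begin{lem}
  \label{lem_fit}
  If $x$ and $x'$ both fit $p$ to depth $n$, then
  $d(x,x')<2^{1-n}\rho$.  If $x$ fits $p$ to every depth and $p$ is
  partial computable in $y$, then $x\leq_Ty$.
\end{lem}

\begin{proof}
  We prove the first statement by induction, the case $n=0$ being the
  triangle inequality.  Suppose that $x\neq x'$ fit $p$ to depth
  $n+1$.  Then $x-x'$ is represented by a nonzero vector $v$ with
  $|v|=d(x,x')<2\rho$.  There are at least $128$ elements $s$ such
  that both $sx$ and $sx'$ fit $p_s$ to depth $n$, and by
  Lemma~\ref{lem_group} one of them satisfies $|sv|\geq2|v|$.  Since
  $|sv|<1/2$, we have $d(sx,sx')=|sv|$.  Hence $2d(x,x')\leq
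  d(sx,sx')<2^{1-n}\rho$, as required.

  For the second statement, the set of points which fit $p$ to depth
  $n$ is open and nonempty, so it contains a rational point.  The fact
  that a given rational point fits $p$ to depth $n$ can be verified
  effectively from finitely many values of $p$.  Thus $y$ can search
  until it finds such a point, and the point it finds lies within
  $2^{1-n}\rho$ of $x$.
\end{proof}

We now combine the two lemmas.  The recursive bound on the error is
modeled on \cite[Section~3.2]{steifer}.

\begin{prop}
  \label{prop_decode}
  Let $g\colon\TT\to\omega^\omega$ and $\delta\leq1/128$.  Suppose
  that there are Turing functionals $\Pi$ and $\Psi_s$, for $s\in S$,
  and a measurable set $U$ with $\mu(U)\leq\delta$, such that for all
  $x\notin U$:
  \begin{itemize}
  \item $\Pi(g(x))$ is a rational point at distance less than $\rho$
    from $x$;
  \item $\Psi_s(g(x))=g(sx)$ for every $s\in S$.
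  \end{itemize}
  Then $x\leq_Tg(x)$ for all $x$ outside a set of measure at most
  $2\delta$.
\end{prop}

\begin{proof}
  To each $y\in\omega^\omega$ we associate the reading
  \[p^y(s_1,\ldots,s_k)=\Pi(\Psi_{s_k}\cdots\Psi_{s_1}(y)).
  \]
  Here each oracle query is answered by running the next functional in
  the composition, so the intermediate outputs need not be total.  The
  reading $p^y$ is partial computable in $y$, and
  $(p^y)_s=p^{\Psi_s(y)}$ whenever $\Psi_s(y)$ is total.

  Let $B_0=U$ and $B_{n+1}=U\cup B_n^+$.  These sets are increasing,
  and Lemma~\ref{lem_expand} gives $\mu(B_n)\leq2\delta$ by induction.
  We claim that each $x\notin B_n$ fits $p^{g(x)}$ to depth $n$.  This
  is clear for $n=0$.  If $x\notin B_{n+1}$, then $x\notin U$, so $x$
  fits $p^{g(x)}$ to depth $0$ and $(p^{g(x)})_s=p^{g(sx)}$ for all
  $s$.  Moreover $sx\notin B_n$ for at least $192$ elements $s$, and
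  the claim follows from the inductive hypothesis.  By
  Lemma~\ref{lem_fit}, we have $x\leq_Tg(x)$ for all
  $x\notin\bigcup_nB_n$.
\end{proof}

The functionals will be supplied by the following standard fact.

\begin{lem}
  \label{lem_table}
  Let $Z\subset\TT$ be a conull Borel set, let $g\colon
  Z\to\omega^\omega$ be a Borel injection, and let $H\colon
  Z\to\omega$ be Borel.  For each $\delta>0$ there is a finite table
  which, for all $x$ outside a set of measure at most $\delta$,
  returns $H(x)$ from a fixed finite set of entries of $g(x)$.
\end{lem}

\begin{proof}
  Since $g$ is a Borel isomorphism onto its image, the sets
  $\{x:g(x)(i)=j\}$ generate the Borel subsets of $Z$.  Hence every
  Borel subset of $Z$ can be approximated in measure by finite Boolean
  combinations of them.  Apply this to $H^{-1}(0),\ldots,H^{-1}(m)$
  for a sufficiently large $m$.
\end{proof}

\section{Treeable relations and degrees}

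Recall that $f$ is a \emph{homomorphism} from $E$ to $F$ if
$x\mathrel{E}y$ implies $f(x)\mathrel{F}f(y)$.  A countable-to-one
Borel homomorphism is called a \emph{weak reduction}, and a countable
Borel equivalence relation is \emph{weakly universal} if $E_\infty$
weakly reduces to it.  Any Borel reduction from a countable relation
is a weak reduction.  We shall need two classical theorems.  The first
is the Lusin-Novikov theorem \cite[Theorem~18.10]{kechris}, by which a
countable-to-one Borel function $g$ has Borel range, and admits a
Borel function $\ell$ into $\omega$ such that $x\mapsto(\ell(x),g(x))$
is injective.  The second is Martin's cone theorem
\cite{martin68,martin75}, by which every Turing invariant Borel set
either contains or is disjoint from a cone $\{y:y\geq_Tz\}$.

By the Feldman-Moore theorem, there are Borel bijections
$C_0,C_1,\ldots$ of $\TT$ such that $t\equiv_Tt'$ if and only if
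$t'=C_nt$ for some $n$.  Let the free group $G$ act on $\TT\times\TT$
by
\[a_i\cdot(t,x)=(t,a_ix),\qquad b\cdot(t,x)=(t,bx+t),\qquad
c_n\cdot(t,x)=(C_nt,c_nx).
\]
(The generators $c_n$ will play no role until the last section.)  Let
$X$ be the set of points with trivial stabilizer, and let $D$ be the
orbit relation on $X$.  Being induced by a free Borel action of a free
group, $D$ is treeable.  So is the disjoint union $D\sqcup D$ of two
copies of $D$, and hence
\[D\leq_BD\sqcup D\leq_B\ET.
\]

Each section $X_t=\{x:(t,x)\in X\}$ is conull.  Indeed, for fixed $t$
and $\gamma\in G$, the second coordinate of $\gamma\cdot(t,x)$ has the
form $\gamma x+z$, where $z$ does not depend on $x$.  If
$\gamma\neq1$, then the solutions of $\gamma x+z=x$ lie in a coset of
a proper closed subgroup of $\TT$, and this is a null set.

Let $D_t$ be the equivalence relation on $X_t$ generated by the
measure-preserving maps $x\mapsto a_ix$ and $x\mapsto bx+t$.  By an
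\emph{almost everywhere} weak reduction from $D_t$, we mean a weak
reduction from its restriction to some conull Borel set.  We may
always take this set to be invariant.

\begin{thm}
  \label{thm_recover}
  Let $t\in\TT$, and let $g$ be an almost everywhere weak reduction
  from $D_t$ to $\Tur$.  Then $t\oplus x\leq_Tg(x)$ for almost all
  $x$.
\end{thm}

\begin{proof}
  Prefixing $g(x)$ with the Lusin-Novikov tag $\ell(x)$ does not
  change its degree, so we may suppose that $g$ is an injection into
  $\omega^\omega$.  Let $H(x)$ code the first rational point at
  distance less than $\rho$ from $x$, together with, for each $s\in
  S$, the least index of a program computing $g(sx)$ from $g(x)$.
  Given $0<\delta\leq1/128$, take a table for $H$ as in
  Lemma~\ref{lem_table}.  Let $\Pi$ consult the table and output the
  rational point found there, and let $\Psi_s$ consult the table and
  run the program found there.  Extending $g$ arbitrarily to $\TT$, we
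  see that Proposition~\ref{prop_decode} applies.  Since $\delta$ was
  arbitrary, $x\leq_Tg(x)$ for almost all $x$.

  It follows that for almost all $x$ we also have
  $bx+t\leq_Tg(bx+t)\equiv_Tg(x)$.  Subtracting $bx$, we conclude that
  $t\leq_Tg(x)$.
\end{proof}

Thus the range of any weak reduction from $D$ to $\Tur$ meets every
cone.  We can now run the argument of Dougherty and Kechris \cite{dk},
which is also the last step of Steifer's proof that
$E_\infty\not\leq_B\Tur$.

\begin{thm}
  \label{thm_turing}
  The universal treeable relation $\ET$ is not Borel reducible to
  $\Tur$.
\end{thm}

\begin{proof}
  Otherwise there is a Borel reduction from $D\sqcup D$ to $\Tur$.
  The Turing saturations of the images of the two copies are disjoint,
  and they are Borel by the Lusin-Novikov theorem.  By
  Theorem~\ref{thm_recover}, each of them meets every cone.  This
  contradicts the cone theorem.
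\end{proof}

Coskey and Hamkins \cite[Section~4]{ch} asked whether $E_\infty$
reduces to the relation $\equiv_\infty$ of having the same infinite
time degree.  For computable reductions, the obstruction is again
present among the treeable relations.

\begin{prop}
  There is no infinite time computable reduction from $\ET$ to
  $\equiv_\infty$.
\end{prop}

\begin{proof}
  Borel functions are infinite time computable, so otherwise there is
  such a reduction from $D\sqcup D$.  Let $g_0,g_1$ be its
  restrictions to the two copies, and choose $t\in\TT$ which computes
  its real parameter.  Then $g_i(t,x)$ is infinite time computable
  from $t\oplus x$.

  For the converse, we repeat the proof of Theorem~\ref{thm_recover}
  with infinite time programs.  Infinite time semidecidable sets are
  measurable \cite[Section~2]{ch}, so $g_i(t,\cdot)$ and the
  corresponding function $H$ are Borel on a conull set.  The value
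  $p^y(s_1,\ldots,s_k)$ is now obtained by running $k+1$ programs in
  succession, and is undefined if one of them fails to halt.  An
  infinite time machine can simulate all of these computations at
  once, so it can carry out each of the searches in
  Lemma~\ref{lem_fit}, and halt after completing all of them.  Hence
  $t\oplus x$ is infinite time computable from $g_i(t,x)$ for almost
  all $x$.  But then $g_0(t,x)\equiv_\infty g_1(t,x)$ for almost all
  $x$, a contradiction.
\end{proof}

Thomas \cite{thomas-mc} deduced from Martin's conjecture that every
countable Borel equivalence relation ceases to be weakly universal
once a suitable null set is removed.  Steifer's theorem suffices for
that conclusion, and Theorem~\ref{thm_recover} gives a stronger one.

\begin{cor}
  Let $F$ be a countable Borel equivalence relation on $Y$, and let
  $\nu$ be a Borel probability measure on $Y$.  There is an invariant
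  conull Borel set $Y_0$ such that $\ET$ does not weakly reduce to
  $F\res Y_0$.
\end{cor}

\begin{proof}
  Let $j$ be a Borel reduction from $F$ to $E_\infty$.  Since shifts
  preserve Turing degrees, $j$ is a weak reduction from $F$ to $\Tur$.
  Each $j(y)$ computes only countably many points of $\TT$, so by
  Fubini's theorem there is $t$ such that
  $Y_0=\{y:t\not\leq_Tj(y)\}$ is conull.  By
  Theorem~\ref{thm_recover}, $D_t$ does not weakly reduce to $F\res
  Y_0$, and hence neither does $\ET$.
\end{proof}

The proof of Theorem~\ref{thm_turing} uses uncountably many of the
relations $D_t$, and so it does not answer the following.

\begin{question}
  Is every treeable relation, equipped with a Borel probability
  measure, Borel reducible to $\Tur$ off a null set?
\end{question}

\section{Infinite time universality}

We now construct the relation $E^*$.  The plan is to decorate each
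orbit of $E_\infty$ with layers of labels, where each layer is
infinite time computable from the earlier ones, but can never be
hyperarithmetic in them.

By a theorem of Kleene, there is a $\Pi^0_1$ set
$P\subset\omega^\omega\times\omega^\omega$ such that each section
$P_z$ is nonempty and has no member in $\Delta^1_1(z)$.  (Write the
$\Sigma^1_1$ relation $y\notin\Delta^1_1(z)$ as the projection of a
$\Pi^0_1$ relation, and let $P_z$ consist of the joins of such $y$
with their witnesses.)  Let $F_2$ act on $2^{F_2}$ and on
$W=(\omega^\omega)^{F_2}$ by $(\gamma w)(\eta)=w(\gamma^{-1}\eta)$,
and let it act coordinatewise on sequences
\[\vec w=(w_0,w_1,w_2,\ldots)\in2^{F_2}\times W\times W\times\cdots.
\]
We code all of these objects as reals using a computable enumeration
of $F_2$, and we write $\vec w\res n$ for the real coding
$(w_0,\ldots,w_{n-1})$.

\begin{defn}\
  \begin{itemize}
  \item Let $W^*$ be the set of all $\vec w$ such that $(\gamma
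    w_n)(1)\in P_{(\gamma\vec w)\res n}$ for every $n\geq1$ and
    $\gamma\in F_2$.
  \item Let $E^*$ be the orbit relation of $F_2$ on $W^*$, and let
    $E^*_T$ be its restriction to those $\vec w$ for which $w_0$ has
    trivial stabilizer.
  \end{itemize}
\end{defn}

The set $W^*$ is invariant and $\Pi^0_1$, so $E^*$ is a countable
Borel equivalence relation.  The relation $E^*_T$ is induced by a free
action of $F_2$, so it is treeable.

\begin{thm}\
  \label{thm_main}
  \begin{itemize}
  \item We have $E_\infty\leq_cE^*$ and $\ET\leq_cE^*_T$, by
    reductions which are universally measurable.
  \item There is no weak reduction from $\ET$ to $E^*$.  In
    particular, $E^*<_BE_\infty$ and $E^*_T<_B\ET$.
  \end{itemize}
\end{thm}

The second statement depends on the next result, whose proof shows
that finitely many layers of the output already compute the input.

\begin{prop}
  \label{prop_layers}
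  Let $t\in\TT$, and let $g$ be an almost everywhere weak reduction
  from $D_t$ to $E^*$.  Then $g(x)\notin\Delta^1_1(t\oplus x)$ for all
  $x$ in some set of positive measure.
\end{prop}

Let us first see how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
  Let $\lambda(z)$ be the lexicographically least member of $P_z$.
  Given $w_0\in2^{F_2}$, define $\sigma(w_0)=\vec w$ by recursion on
  $n\geq1$:
  \[w_n(\gamma^{-1})=\lambda\bigl((\gamma\vec w)\res n\bigr).
  \]
  Clearly $\sigma$ is an injection into $W^*$.  It is also
  equivariant.  Indeed, if $\sigma(\eta w_0)$ and $\eta\vec w$ agree
  below $n$, then the $n^{\mathrm{th}}$ layer of $\sigma(\eta w_0)$
  takes at $\gamma^{-1}$ the value
  \[\lambda\bigl((\gamma\eta\vec w)\res n\bigr)
  =w_n(\eta^{-1}\gamma^{-1})=(\eta w_n)(\gamma^{-1}).
  \]
  It follows that $\sigma$ reduces $E_\infty$ to $E^*$ and $\ET$ to
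  $E^*_T$.

  The set $P_z$ consists of the branches of a tree computable
  uniformly from $z$.  An infinite time Turing machine can decide
  whether a tree is wellfounded \cite{hl}, and so it can find the
  successive entries of $\lambda(z)$ by $\omega$ many such tests.
  Running this subroutine for each $\gamma$, one layer after another,
  it computes $\sigma$.  Moreover, $\lambda$ is measurable with
  respect to the $\sigma$-algebra generated by the analytic sets.  The
  universally measurable functions are closed under composition and
  countable products, so $\sigma$ is universally measurable.

  For the second statement, a weak reduction from $\ET$ to $E^*$ would
  give a weak reduction $g$ from $D$ to $E^*$.  Choose $t\in\TT$ which
  computes a Borel code for $g$.  Then $g(t,\cdot)$ is a weak
  reduction from $D_t$ to $E^*$, and $g(t,x)\in\Delta^1_1(t\oplus x)$
  for every $x\in X_t$.  This contradicts
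  Proposition~\ref{prop_layers}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_layers}]
  Choose a Borel function $\ell$ into $\omega$ such that
  $x\mapsto(\ell(x),g(x))$ is injective.  For $s\in S$, let
  $\gamma_s(x)$ be the first element of $F_2$ such that
  $g(sx)=\gamma_s(x)g(x)$.  Let $H(x)$ code the first rational point
  at distance less than $\rho$ from $x$, together with $\ell(sx)$ and
  $\gamma_s(x)$ for each $s\in S$.  By Lemma~\ref{lem_table}, there is
  a finite table which returns $H(x)$ from $\ell(x)$ and finitely many
  entries of $g(x)$, outside a set of measure at most $1/128$.  Fix
  $n\geq1$ so large that all of these entries belong to $g(x)\res n$,
  and let
  \[g'(x)=\langle\ell(x)\rangle^\frown\bigl(g(x)\res n\bigr).
  \]
  The single group element $\gamma_s(x)$ carries each layer of $g(x)$
  to the corresponding layer of $g(sx)$.  Hence $g'(sx)$ is uniformly
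  computable from $g'(x)$ and $H(x)$.  Proposition~\ref{prop_decode}
  therefore applies to $g'$, and we obtain $x\leq_Tg(x)\res n$ outside
  a set of measure at most $1/64$.

  Consequently, on a set of measure at least $31/32$ we have both
  $x\leq_Tg(x)\res n$ and $bx+t\leq_Tg(bx+t)\res n$.  Since
  $g(bx+t)\res n$ is a shift of $g(x)\res n$, it follows for these $x$
  that
  \[t\oplus x\leq_Tg(x)\res n.
  \]
  But $g(x)\in W^*$, so $g(x)$ computes a member of $P_{g(x)\res n}$.
  Thus $g(x)\notin\Delta^1_1(g(x)\res n)$, and so
  $g(x)\notin\Delta^1_1(t\oplus x)$.
\end{proof}

A universally measurable function is Borel off a null set for any
given measure.  We therefore obtain the answer to the question of
Marks, Slaman and Steel, together with its treeable analog.

\begin{cor}
  The relation $E^*$ is measure universal but not weakly universal.
  The relation $E^*_T$ is measure universal among the treeable
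  relations but is not universal treeable.
\end{cor}

We next show that many Borel degrees collapse to that of $E_\infty$.
We shall use a consequence of Popa's cocycle superrigidity theorem due
to Thomas \cite{thomas-popa}.  Let $\Gamma=\SL_3(\ZZ)\times K$, where
$K$ is a countable group, and let $E_\Gamma$ be the shift relation on
the free part of $2^\Gamma$, with the coin-flipping measure.  Suppose
that there is a Borel homomorphism from $E_\Gamma$ to the orbit
relation of a free Borel action of a countable group $\Lambda$, which
does not map any conull set into a single class.  Thomas's theorem
states that there is then a group homomorphism $\Gamma\to\Lambda$ with
finite kernel.

\begin{thm}
  There is an assignment $A\mapsto F_A$ of countable Borel equivalence
  relations to Borel sets $A\subset2^\omega$ such that
  $E_\infty\leq_cF_A$ for every $A$, and $F_A\leq_BF_{A'}$ if and only
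  if $A\subset A'$.
\end{thm}

\begin{proof}
  Let $\{Q_z:z\in2^\omega\}$ be a Borel family of infinite, pairwise
  almost disjoint sets of primes greater than $3$.  Put
  $\Gamma_z=\SL_3(\ZZ)\times\bigoplus_{q\in Q_z}\ZZ/q\ZZ$, and let
  \[F_A=E^*\sqcup\bigsqcup_{z\in A}(E_{\Gamma_z}\times D).
  \]
  Then $E_\infty\leq_cF_A$ by Theorem~\ref{thm_main}, and clearly
  $A\subset A'$ implies $F_A\leq_BF_{A'}$.

  For the converse, it suffices to show that if $z\notin A'$, then
  there is no Borel reduction $g$ from $E_{\Gamma_z}\times D$ to
  $F_{A'}$.  Suppose that there is one, and fix $(t,x)\in X$.  By
  ergodicity, the map $r\mapsto g(r,t,x)$ sends an invariant conull
  set into a single summand of $F_{A'}$.  If this summand were
  $E_{\Gamma_{z'}}\times D$, then Thomas's theorem would give a
  homomorphism $\Gamma_z\to\Gamma_{z'}\times G$ with finite kernel.
  This is impossible, since $Q_z\smallsetminus Q_{z'}$ is infinite and
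  the latter group has no element whose order lies in this set.  So
  the summand is $E^*$.

  By Fubini's theorem, for each $t$ there is a conull set of $r$ such
  that $g(r,t,x)\in W^*$ for almost all $x$.  By uniformization for
  Borel sets with sections of positive measure
  \cite[Corollary~18.7]{kechris}, we may choose such an $r=r(t)$ as a
  Borel function of $t$.  Now let $t$ compute a Borel code for the map
  $(t',x)\mapsto g(r(t'),t',x)$.  Then $x\mapsto g(r(t),t,x)$
  contradicts Proposition~\ref{prop_layers}.
\end{proof}

Our method depends on the expansion in Lemma~\ref{lem_expand}, and it
says nothing about reductions \emph{to} the remaining benchmark.  We
have not been able to decide the following.

\begin{question}
  If $E$ is a countable Borel equivalence relation and $E\leq_cE_0$,
  must $E\leq_BE_0$?
\end{question}

\section{The complexity of universality}

Adams and Kechris \cite{ak} proved that Borel reducibility is
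$\mathbf\Sigma^1_2$-complete as a binary relation on the codes for
countable Borel equivalence relations.  We conclude by showing that
this remains true when the left-hand side is fixed to be $E_\infty$ or
$\ET$.  For $E_\infty$, one could use Steifer's theorem in place of
Theorem~\ref{thm_recover} below.

\begin{thm}
  Each of the following properties of a countable Borel equivalence
  relation is $\mathbf\Sigma^1_2$-complete in the codes: being
  universal, being weakly universal, and being universal treeable.
\end{thm}

\begin{proof}
  Each property asserts the existence of one or two Borel codes
  satisfying a $\mathbf\Pi^1_1$ condition, and so it is
  $\mathbf\Sigma^1_2$.

  Let $A\subset2^\omega$ be $\mathbf\Sigma^1_2$.  There is a
  continuous assignment of trees $T_{z,w}$ on $\omega$ such that $z\in
  A$ if and only if $T_{z,w}$ is wellfounded for some $w\in2^\omega$.
  Let
  \[Y_z=\{(w,y)\in2^\omega\times2^{F_2}:
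  y\text{ computes no infinite branch of }T_{z,w}\}.
  \]
  This set is Borel, and it is invariant under the shift action of
  $F_2$ on the second coordinate.  Let $R_z$ be the orbit relation on
  $Y_z$, and let $R'_z$ be its restriction to the free part, which is
  treeable.  Codes for these relations can be found continuously from
  $z$.  If $z\in A$, then some section of $Y_z$ is all of $2^{F_2}$,
  so $R_z$ is universal and $R'_z$ is universal treeable.  It remains
  to show that if $z\notin A$, then $D$ does not weakly reduce to
  $R_z$.

  Suppose that $(t,x)\mapsto(w(t,x),y(t,x))$ is such a weak reduction.
  The function $w$ is $D$-invariant, so by ergodicity each
  $w(t,\cdot)$ is almost everywhere equal to a constant $\bar w(t)$.
  The function $\bar w$ is Borel.  Since $w(C_nt,c_nx)=w(t,x)$ and
  $c_n$ preserves $\mu$, it is also constant on Turing degrees.
  Applying the cone theorem to each of its digits, we find that $\bar
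  w$ takes a constant value $w_0$ on some cone.

  Since $z\notin A$, the tree $T_{z,w_0}$ has an infinite branch.
  Choose $t$ in the cone which computes one.  On the conull set where
  $w(t,x)=w_0$, the map $x\mapsto y(t,x)$ is a weak reduction from
  $D_t$ to $\Tur$.  By Theorem~\ref{thm_recover}, there is an $x$ in
  this set such that $y(t,x)$ computes $t$, and therefore computes a
  branch of $T_{z,w_0}$.  This contradicts the fact that
  $(w_0,y(t,x))\in Y_z$.
\end{proof}

Figure~\ref{fig_summary} shows the positions of the new relations
among the benchmarks.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}
\node (e0) at (0,0) {$E_0$};
\node (est) at (-1,1.3) {$E^*_T$};
\node (et) at (-3,2.7) {$\ET$};
\node (es) at (0,2.7) {$E^*$};
\node (tur) at (2.5,2.7) {$\Tur$};
\node (ei) at (0,4.4) {$E_\infty$};
\draw[->] (e0) -- (est);
\draw[->] (e0) -- (tur);
\draw[->] (est) -- (et);
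\draw[->] (est) -- (es);
\draw[->] (et) -- (ei);
\draw[->] (es) -- (ei);
\draw[->] (tur) -- (ei);
\draw[->,densely dotted] (ei) to[bend left=35] (es);
\draw[->,densely dotted] (et) to[bend right=35] (est);
\end{tikzpicture}
\end{center}
\caption{Solid arrows are Borel reductions.  Dotted arrows are
  infinite time computable reductions which cannot be replaced by
  Borel ones.  There is no Borel reduction from $\ET$ to either $E^*$
  or $\Tur$.\label{fig_summary}}
\end{figure}

\end{document}
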